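# Hoffman's relation and the finite double shuffle relations generate all regularised double shuffle relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the finite double shuffle relations and Hoffman's relation generate the whole ideal of regularised double shuffle relations for multiple zeta values, in every weight. The same holds for alternating sums and, in Racinet's normalisation, for multiple polylogarithms at all roots of unity. The proof compares the shuffle and stuffle extensions of a partially defined character. It shows that the transfer element relating them is rigid.

## 1. Introduction

Let $A=\mathbb Q\oplus x\,\mathbb Q\langle x,y\rangle\, y$. The map
$$\zeta:\ x^{k_1-1}y\cdots x^{k_r-1}y\longmapsto \sum_{m_1>\dots>m_r>0}m_1^{-k_1}\cdots m_r^{-k_r}$$
is multiplicative on $A$ for both the shuffle product $\mathbin{\sqcup\!\sqcup}$ and the stuffle product $*$. Put $\operatorname{ds}(u,v)=u\mathbin{\sqcup\!\sqcup}v-u*v$. Then $\zeta$ vanishes on:

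* the **finite double shuffle relations** $\operatorname{ds}(u,v)$, for $u,v\in A$;
* **Hoffman's relations** $\operatorname{ds}(y,v)$, for $v\in A$ [H1, H2].

Let $I\subset (A,\mathbin{\sqcup\!\sqcup})$ be the ideal generated by these two families. It is contained in the ideal $J$ of **regularised** (or extended) double shuffle relations of Ihara–Kaneko–Zagier [IKZ] and Racinet [R], recalled in §2.

There are two standard conjectural presentations of the algebra of multiple zeta values. One is $\ker\zeta=J$ [IKZ, R]. The other, which goes back to computations of Minh, Jacob, Petitot and Oussous [MJPO], is $\ker\zeta=I$. The sufficiency of the two smaller families is still stated as a separate, stronger conjecture in [B, §2.5]. The algebraic problem that separates the two presentations is whether $I=J$.

**Previous results.** To my knowledge, the best results valid in all weights are those of [IKZ, Theorems 2 and 3]. They show that $J$ is generated by the finite double shuffle relations together with either of the families
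$$\operatorname{reg}(y^m*v)\quad(m\ge1,\ v\in A),\qquad\qquad \partial_m(v)\quad(m\ge 1,\ v\in A).$$
Here $\operatorname{reg}$ is shuffle regularisation, and $\partial_m$ is the derivation with $\partial_mx=-\partial_my=x(x+y)^{m-1}y$. In both families, $m=1$ is Hoffman's relation. The evidence that $m=1$ suffices came from machine computation in bounded weight, reaching weight 20 in Kaneko–Noro–Tsurumaki [KNT]. Machide [M] has related computations over $\mathbb F_2$ up to weight 22.

**Theorem 1.** *We have $I=J$. That is, let $K$ be a commutative $\mathbb Q$-algebra and $Z:A\to K$ a unital linear map that is multiplicative for both products and satisfies Hoffman's relations. Then $Z$ satisfies all regularised double shuffle relations.*

Thus the conjectures $\ker\zeta=I$ and $\ker\zeta=J$ are equivalent. In the presence of the finite double shuffle relations, the first derivation relation implies all the others. Theorem 2 in §2 extends the result to roots of unity.

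Theorem 1 concerns ideals. I do not prove that the generators of $I$ already span it as a vector space, nor that $\ker\zeta=J$.

**Method.** We phrase the reduction in §2 in the language of Ebrahimi-Fard, Manchon, Singer and Zhao [EMSZ], developed there for multiple zeta values at integers of arbitrary sign. Two extensions of a character given on a coideal are compared through their convolution quotient. This *transfer element* lies in the group of elements vanishing on that coideal, and the extensions form a torsor.

We apply this comparison to two extensions that are characters for *different* products. Hoffman's relation says that their transfer element vanishes on a larger coideal than it does a priori. The new step, Theorem 4, shows that infinitesimally this determines the transfer element. Racinet's torsor theorem then gives the equality of ideals.

## 2. The transfer element

Let $G$ be the group of $N$-th roots of unity. Multiple zeta values are the case $N=1$, where all indices in $G$ can be ignored.

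Let $V$ be the free $\mathbb Q$-algebra on the letters $x$ and $x_g$ ($g\in G$), and put $y=x_1$. The *weight* of a word is its length. Its *depth* is the number of its letters other than $x$. We write $(u|w)$ for the coefficient of $w$ in $u$.

Let $W$ be the span of the words not ending in $x$, and let $\pi:V\to W$ be the projection with kernel $Vx$. Let $A\subset W$ be the span of the *convergent* words, those that also do not begin with $y$. Both spaces contain the empty word $1$.

Write $W=\bigoplus_{h\in G}W_h$, where the words ending in $x_h$ lie in $W_h$ and $1\in W_1$. Let $t_h$ be the automorphism of $V$ given by $x\mapsto x$ and $x_g\mapsto x_{hg}$. Put
$$u\circ v=u\,t_h(v)\qquad(u\in W_h,\ v\in W).$$
Then $(W,\circ)$ is the free algebra on the elements $y_{k,a}=x^{k-1}x_a$, for $k\geq1$ and $a\in G$. Set $y_{0,1}=1$, and $y_{0,a}=0$ for $a\ne1$. The formula
$$\Delta_*y_{k,a}=\sum_{i+j=k,\ bc=a}y_{i,b}\otimes y_{j,c}\qquad(i,j\ge0)$$
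makes $(W,\circ)$ a Hopf algebra. The stuffle product $*$ is the transpose of $\Delta_*$.

We use the standard facts that $A$ is closed under both products, and that $(V,\mathbin{\sqcup\!\sqcup})=A[x,y]$ and $(W,*)=A[y]$ are polynomial algebras over $A$ [H2, R].

A character $Z:(A,\mathbin{\sqcup\!\sqcup})\to K$ therefore extends uniquely to a shuffle character of $V$ killing $x$ and $y$. Let $\Phi_Z$ be the generating series of this extension, and put
$$\Gamma_Z=\exp\Big(\sum_{n\ge2}\frac{(-1)^{n-1}}{n}Z(x^{n-1}y)\,y^n\Big).$$
The *regularised double shuffle relations* say that $\Gamma_Z\,\pi\Phi_Z$ is group-like for $\Delta_*$. They define a homogeneous ideal $J\subset A$. This is Racinet's formulation; see [BY] for its equivalence with that of [IKZ].

Define $I$ as in §1, and let $\mathfrak m$ be the augmentation ideal of $(A,\mathbin{\sqcup\!\sqcup})$. For $N\le 2$ put $P=0$. For $N\ge3$ let $P$ be the ideal generated by Racinet's weight-one relations
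$$(N-2)(x_{\omega^k}-x_{\omega^{-k}})-(N-2k)(x_\omega-x_{\omega^{-1}}),\qquad \omega=e^{2\pi i/N},\quad 1\le k\le N/2 .$$
These elements are zero for $N=3,4$.

**Theorem 2.** *For every $N$ we have $I+\mathfrak m^2=J+\mathfrak m^2$ and $I+P=J+P$. In particular, $I=J$ for $N\le4$.*

Suppose that $Z$ satisfies the finite double shuffle relations. Then it also extends uniquely to a stuffle character of $W$ killing $y$. Let $X_Z$ be the generating series of that extension. It is a group-like element of the completion $\widehat W_K$ of $W\otimes K$. Define the **transfer element**
$$\tau_Z=X_Z\circ(\pi\Phi_Z)^{-1},$$
where the inverse is taken for $\circ$.

The set of words of $W$ not beginning with $y^k$ is closed under taking $\circ$-prefixes. This is the coideal condition of [EMSZ]. Dually, $y^k\widehat W_K$ is a right ideal, so $T_k=1+y^k\widehat W_K$ is a group for each $k\geq 1$.

**Lemma 3.** *Let $Z$ satisfy the finite double shuffle relations.*

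1. *We have $\tau_Z\in T_1$.*
2. *$Z$ satisfies Hoffman's relations if and only if $\tau_Z\in T_2$.*
3. *$Z$ kills $J$ if and only if $\tau_Z\in K[[y]]$. In that case $\tau_Z=\Gamma_Z$.*

*Moreover, $I\subset J$.*

*Proof.* We have $\tau_Z\in T_k$ if and only if $X_Z-\pi\Phi_Z\in y^k\widehat W_K$. The two series agree on convergent words, which gives (1).

For a convergent word $w$ we have $y\mathbin{\sqcup\!\sqcup}w=yw+u$ and $y*w=yw+v$, with $u,v\in A$. Hence
$$(X_Z-\pi\Phi_Z\,|\,yw)=-Z(v)+Z(u)=Z(\operatorname{ds}(y,w)).$$
This gives (2).

Let $Z$ be any shuffle character killing $J$. The group-like series $\Gamma_Z\pi\Phi_Z$ agrees with $Z$ on $A$ and has no term $y$. So $Z$ satisfies the finite double shuffle relations, this series equals $X_Z$, and $\tau_Z=\Gamma_Z\in T_2$. Taking $K=A/J$ and using (2) shows that $I\subset J$.

Conversely, suppose that $\tau_Z\in K[[y]]$. Since $(\Phi_Z|y^n)=0$ for $n\geq1$, we get $\tau_Z=\sum_n(X_Z|y^n)y^n$. Under $*$, the words $y^n$ and $x^{n-1}y$ are related as elementary symmetric functions and power sums [H2]. Newton's identities give $\tau_Z=\Gamma_Z$. Hence $\Gamma_Z\pi\Phi_Z=X_Z$ is group-like. ∎

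The main step is the following rigidity statement, proved in §§3–4.

**Theorem 4.** *Let $\psi\in V$ be a Lie polynomial and let $\chi\in W$ be primitive for $\Delta_*$, both homogeneous of weight $n$. If $\chi-\pi\psi\in y^2W$, then $\chi-\pi\psi\in\mathbb Q\,y^n$.*

This is trivial for $n\le2$, so **in §§3–4 we assume $n\ge3$**.

## 3. Two equations common to both kinds of primitive elements

### 3.1. Operators

We use the following linear maps on $V$.

* $L$ deletes the first letter of a word if it is $x$ or $y$, and kills all other words.
* $R'$ deletes the last letter if it is $x$ or $y$, and kills all other words.
* $R$ deletes the last letter if it is $y$, and kills all other words.
* $\partial$ is the derivation sending $x$ and $y$ to $1$, and the other letters to $0$.
* $\partial_x$ is the derivation sending $x$ to $1$, and the other letters to $0$.
* $S$ is the anti-automorphism sending each letter to its negative.
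* $\iota$ is the automorphism with $\iota(x)=-x+\sum_gx_g$ and $\iota(x_g)=x_{g^{-1}}$.

The maps $S$ and $\iota$ are commuting involutions. Put $\theta=\iota S$ and $z=\theta(x)=x-\sum_g x_g$. Splitting off the first or last letter of a word gives
$$LR=RL,\quad R\partial=\partial R+RR',\quad L\partial=\partial L+L^2,\quad SR'=-LS,\quad \theta R=-L\theta. \tag{1}$$

The map $\partial_x$ restricts to the $\circ$-derivation $y_{k,a}\mapsto(k-1)y_{k-1,a}$ of $W$. Let
$$E_1=\big((\,\cdot\,|y)\otimes\mathrm{id}\big)\Delta_* .$$
This is the $\circ$-derivation $y_{k,a}\mapsto y_{k-1,a}$. Their sum $E=E_1+\partial_x$ is the $\circ$-derivation $y_{k,a}\mapsto k\,y_{k-1,a}$. All three preserve each $W_h$.

Define $D:V\to V$ by $D1=0$ and
$$(Du)\,y=E(uy)\qquad\text{for $u$ of positive weight.}$$
The map $D$ lowers depth by at most one, and $Dx^k=(k+1)x^{k-1}$ for $k\geq1$.

For a word $u=x^{k_0}x_{g_1}x^{k_1}\cdots x_{g_r}x^{k_r}$, put $g_0=g_{r+1}=1$ and $a_j=g_{j+1}/g_j$. Then
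$$uy=y_{k_0+1,a_0}\circ\cdots\circ y_{k_r+1,a_r}. \tag{2}$$
Reversing $u$ reverses the order of these factors and inverts each $a_j$. This operation commutes with $E$. So $D$ commutes with reversal, and since $D$ lowers weight by one,
$$DS=-SD. \tag{3}$$

Finally, we use Racinet's section of $\pi$:
$$\sec(u)=\sum_{i\ge0}\frac{(-1)^i}{i!}\,\partial_x^i(u)\,x^i\qquad(u\in W).$$
It satisfies $\pi\sec(u)=u$ and $\partial_x\sec(u)=0$. Conversely, if $\partial_x\sum_i u_ix^i=0$ with $u_i\in W$, then $(i+1)u_{i+1}=-\partial_xu_i$. Hence $\sec(\pi v)=v$ whenever $\partial_xv=0$. This applies to every Lie polynomial of weight at least two.

### 3.2. Identities for stuffle-primitive elements

**Lemma 5.** *Let $\chi\in W$ be $\Delta_*$-primitive of weight $n$, and let $f=\sec\chi$. There is $\kappa\in\mathbb Q$ such that*
$$D(f+Sf)=R'f+LSf+\kappa x^{n-1}, \tag{4}$$
$$D^2(f+Sf)=(n+1)\kappa x^{n-2}, \tag{5}$$
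$$Rf+L\theta f=0. \tag{6}$$

*Proof.* As observed in [R], $\partial_x$ is a coderivation of $\Delta_*$. Indeed, both $\Delta_*\partial_x$ and $(\partial_x\otimes1+1\otimes\partial_x)\Delta_*$ send $y_{k,a}$ to $(k-1)\Delta_*y_{k-1,a}$.

So each $\chi_i=(-\partial_x)^i\chi/i!$ is primitive of weight $n-i$, and $\chi_i=0$ for $i\ge n$. Therefore $E_1\chi_i=(\chi_i|y)\cdot1$, which vanishes unless $i=n-1$. Put $c=(\chi_{n-1}|y)$.

Let $\chi_{i,h}$ be the component of $\chi_i$ in $W_h$. Then $E_1\chi_{i,h}=0$, except that $E_1\chi_{n-1,1}=c$. From $f=\sum_i\chi_ix^i$ we get
$$fy=\sum_{i\geq0,\,h}\chi_{i,h}\circ y_{i+1,h^{-1}},\qquad (R'f)\,y=\sum_{i\geq0,\,h}\chi_{i,h}\circ y_{i,h^{-1}} .$$

The derivation $\partial_x$ kills $fy$. Applying $E_1$ to the first sum therefore gives
$$Df=R'f+c\,x^{n-1}.$$
Applying $E$ to the second sum gives
$$c\,y_{n-1,1}-\sum_{i\geq0,\,h}(i+1)\chi_{i+1,h}\circ y_{i,h^{-1}}+\sum_{i\ge1,\,h}i\,\chi_{i,h}\circ y_{i-1,h^{-1}}=c\,y_{n-1,1}.$$
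So $DR'f=cx^{n-2}$, and hence $D^2f=(n+1)c\,x^{n-2}$.

Now apply $S$ to the formulas for $Df$ and $D^2f$. By (1) and (3),
$$DSf=LSf+(-1)^nc\,x^{n-1},\qquad D^2Sf=(-1)^n(n+1)c\,x^{n-2}.$$
This proves (4) and (5), with $\kappa=(1+(-1)^n)c$.

For (6) we compute the antipode $S_*$ of $(W,\circ,\Delta_*)$. For $N=1$ this computation appears in Ren [Re]. We claim that $S_*y_{k,a}=-z^{k-1}x_a$. Since $t_hz=z$ and $\sum_bx_b=x-z$, the recursion that determines the antipode reduces to the telescoping identity
$$x^{k-1}-z^{k-1}-\sum_{i+j=k,\ i,j\ge1}x^{i-1}(x-z)z^{j-1}=0 .$$
This proves the claim, and shows that $S_*$ preserves each $W_h$.

In (2) we have $a_r\cdots a_j=g_j^{-1}$. Since $S_*$ reverses $\circ$-products,
$$S_*(uy)=(-1)^{r+1}z^{k_r}x_{g_r^{-1}}\cdots x_{g_1^{-1}}z^{k_0}\,y=-\theta(u)\,y .$$
The $W_1$-component of $\chi$ is $(Rf)y$, and $S_*\chi=-\chi$. Hence $\theta Rf=Rf$. By (1), this is (6). ∎

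When $\chi$ comes from an element $\psi$ of the double shuffle Lie algebra and $N=1$, equation (4) amounts to $R'\psi=L\psi$. This is the known special derivation property, stated by Écalle and proved by Schneps, Kawamura and Enriquez–Furusho; see [EF, Re]. Here we need the identities for an arbitrary primitive $\chi$.

Define
$$\mathcal T(u)=R\partial u+L\partial\theta u+R(L-D)(u+Su).$$

**Proposition 6.** *Under the hypotheses of Theorem 4, the element $C=\sec(\chi-\pi\psi)$ lies in $y^2V$ and satisfies*
$$\mathcal T(C)=0,\qquad D^2(C+SC)=0. \tag{7}$$

*Proof.* The map $\sec$ commutes with left multiplication by $y$, so $C\in y^2V$. Also $C=f-\psi$, where $f=\sec\chi$.

We have $\psi+S\psi=0$. Both $\psi$ and $\theta\psi=-\iota\psi$ are Lie polynomials of weight at least two, so $\partial$ kills them. Thus $\mathcal T(\psi)=0$.

Apply $\partial+L$ to (6) and $R$ to (4). Using (1), we obtain
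$$\partial Rf+RLf+L\partial\theta f=0,\qquad RR'f+RLSf-RD(f+Sf)=0 .$$
Since $\partial R+RR'=R\partial$, the sum of these equations is $\mathcal T(f)=0$. Hence $\mathcal T(C)=0$.

By (5), $D^2(C+SC)$ is a multiple of $x^{n-2}$, which has depth $0$. The part of $C$ of depth at most $2$ is a multiple of $y^2x^{n-2}$. That part is zero, because $\partial_x$ preserves depth, $\partial_xC=0$ and $n\ge3$. So every word in $C+SC$ has depth at least $3$, and $D^2(C+SC)$ has no term of depth $0$. It therefore vanishes. ∎

## 4. Proof of Theorem 4

We show that (7) has no solutions in $y^2V$ outside $\mathbb Q[y]$. The idea is to look at the words of $C$ having the fewest letters $y$ at their two ends. This reduces the problem to the following lemma.

Let $p,q$ be commuting variables, and let $d=\partial/\partial p+\partial/\partial q$. For homogeneous polynomials of degree $m$, write $\equiv$ for congruence modulo $\mathbb Qp^m+\mathbb Qq^m$.

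**Lemma 7.** *Let $m\ge2$ and $\varepsilon=\pm1$. Let $a\in p^2\mathbb Q[p,q]$ and $b\in q^2\mathbb Q[p,q]$ be homogeneous of degree $m$, and put $s=a+b$. If*
$$d^2s=0,\qquad (p-\varepsilon q)\,db\equiv s,\qquad (q-\varepsilon p)\,da\equiv s,$$
*then $a=b=0$.*

*Proof.* Put $\delta=p-q$ and $\sigma=p+q$, so that $d\delta=0$ and $d\sigma=2$. The first condition gives
$$s=\alpha\delta^m+\beta\sigma\delta^{m-1},\qquad ds=2\beta\delta^{m-1},$$
for some $\alpha,\beta\in\mathbb Q$. The other two conditions give
$$(p-\varepsilon q)\,da\equiv-\varepsilon s, \tag{8}$$
$$(p-\varepsilon q)\,ds\equiv(1-\varepsilon)s. \tag{9}$$
Note that $\delta^m\not\equiv0$, since $m\geq2$. We first show that $s=0$.

*Case $\varepsilon=1$.* Equation (9) gives $\beta=0$. Then (8) reads $d(\delta a)\equiv-\alpha\delta^m$. Integrating,
$$\delta a=-\tfrac{\alpha}{2}\,\sigma\delta^m+c\,\delta^{m+1}+c'p^{m+1}+c''q^{m+1}$$
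for some constants $c,c',c''$. The coefficient of $pq^m$ in $\delta a$ vanishes. So does the coefficient of $p^mq$ in $\delta b=\alpha\delta^{m+1}-\delta a$. These two conditions read
$$\tfrac{m-1}{2}\alpha+(m+1)c=0,\qquad -(m+1)\alpha-\tfrac{m-1}{2}\alpha+(m+1)c=0 .$$
Subtracting gives $2m\alpha=0$.

*Case $\varepsilon=-1$.* Equation (9) gives $\alpha=0$. Then (8) reads
$$\sigma\,(da-\beta\delta^{m-1})=c'p^m+c''q^m$$
for some constants $c',c''$. At $p=0$ we have $da=0$, so $c''=(-1)^m\beta$. At $q=0$ we have $db=0$, so $da=ds=2\beta p^{m-1}$ and $c'=\beta$. Evaluating at $(p,q)=(1,-1)$ gives $0=c'+(-1)^mc''=2\beta$.

In both cases $s=0$. So $a=-b$ is divisible by $p^2q^2$, and $da$ is divisible by $pq$. The congruence (8) is then the equality $(p-\varepsilon q)\,da=0$. Hence $da=0$, and $a$ is a multiple of $\delta^m$. Since $p$ divides $a$, we get $a=b=0$. ∎

**The filtration.** All the operators in (7) preserve $\mathbb Q[y]$, so they act on the vector space $M=V/\mathbb Q[y]$.

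Call a word a *core* if it is nonempty and neither begins nor ends with $y$. The words $y^iwy^j$, with $w$ a core, form a basis of $M$. Let $F^k\subset M$ be the span of those with $i+j\ge k$. The image of $y^iVy^j$ in $M$ lies in $F^{i+j}$.

Let $U=M/F^1$, which has the cores as a basis. We identify
$$\operatorname{gr}M=\mathbb Q[p,q]\otimes U,\qquad y^iwy^j\longleftrightarrow p^iq^j\otimes w .$$

For a core $w$ we have $y^iwy^j\cdot y=y^i\circ(wy)\circ y^j$. Since $Ey=1$, this gives
$$D(y^iwy^j)=i\,y^{i-1}wy^j+j\,y^iwy^{j-1}+y^i(Dw)y^j .$$
The same formula holds with $\partial$ in place of $D$. The last term lies in $F^{i+j}$. So $D$ and $\partial$ map $F^k$ into $F^{k-1}$, and both induce $d:\operatorname{gr}^kM\to\operatorname{gr}^{k-1}M$.

Next, $L(y^iwy^j)=y^{i-1}wy^j$ for $i\ge1$, while $L(wy^j)=(Lw)y^j\in F^j$. The mirror statements hold for $R$. So $L$ and $R$ also map $F^k$ into $F^{k-1}$. They induce the maps
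$$\ell(p^iq^j)=p^{i-1}q^j,\qquad \rho(p^iq^j)=p^iq^{j-1},$$
respectively, where a monomial with a negative exponent is read as $0$.

Finally, $\iota$ and $S$ preserve each $F^k$. Since $\iota(y)=y$, the map $\iota$ acts on $\operatorname{gr}M$ through the involution it induces on $U$. The map $S$ acts by
$$e(p,q)\otimes w\longmapsto e(-q,-p)\otimes Sw .$$
Hence on $\operatorname{gr}M$ we have $Sd=-dS$, $S\ell=-\rho S$ and $S\rho=-\ell S$.

**The leading term of $C$.** Suppose that the element $C$ of Proposition 6 is nonzero in $M$. Let $0\neq\gamma\in\operatorname{gr}^mM$ be its leading term. Since $C\in y^2V$, we have $m\ge2$, the element $\gamma$ is divisible by $p^2$, and $\bar\gamma=S\gamma$ is divisible by $q^2$.

Read the equations (7) in $\operatorname{gr}^{m-2}M$. They become $d^2(\gamma+\bar\gamma)=0$ and
$$\rho\, d\gamma+\iota\ell\, d\bar\gamma+\rho(\ell-d)(\gamma+\bar\gamma)=0 .$$
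Simplifying the last equation, and then applying $S$, gives
$$\rho\ell(\gamma+\bar\gamma)=(\rho-\iota\ell)\,d\bar\gamma,\qquad \rho\ell(\gamma+\bar\gamma)=(\ell-\iota\rho)\,d\gamma . \tag{10}$$

As $\iota$ is an involution of $U$, there are a sign $\varepsilon$ and a linear form $\varphi:U\to\mathbb Q$ such that $\varphi\iota=\varepsilon\varphi$ and $a:=(1\otimes\varphi)\gamma\ne0$. Put $b=(1\otimes\varphi)\bar\gamma$. Then $d^2(a+b)=0$.

For any polynomial $e$ we have $\rho e=\rho\ell(pe)$ and $\ell e=\rho\ell(qe)$. The kernel of $\rho\ell$ in degree $m$ is $\mathbb Qp^m+\mathbb Qq^m$. Therefore (10) gives
$$a+b\equiv(p-\varepsilon q)\,db,\qquad a+b\equiv(q-\varepsilon p)\,da .$$
Lemma 7 now gives $a=0$, a contradiction.

Hence $C\in\mathbb Qy^n$, and so $\chi-\pi\psi=\pi C\in\mathbb Qy^n$. This proves Theorem 4. ∎

## 5. Proof of Theorems 1 and 2

**Step 1: equality modulo products.** Fix $n\ge1$. Let $\lambda$ be a linear form on $A$, supported in weight $n$, that kills $I+\mathfrak m^2$. Put $K=\mathbb Q[t]/(t^2)$. Then
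$$Z(u)=(u|1)+t\lambda(u)$$
is a shuffle character that kills $I$.

Its two extensions have the form $\Phi_Z=1+t\psi$ and $X_Z=1+t\chi$, with $\psi$ and $\chi$ homogeneous of weight $n$. The element $\psi$ is primitive for the shuffle coproduct, hence a Lie polynomial, and $\chi$ is $\Delta_*$-primitive. We have
$$\tau_Z=1+t(\chi-\pi\psi).$$
By Lemma 3(2), $\chi-\pi\psi\in y^2W$. Theorem 4 then gives $\tau_Z\in K[[y]]$. By Lemma 3(3), $Z$ kills $J$, and so does $\lambda$.

Since the ideals are homogeneous and contained in $\mathfrak m$, this proves
$$I\subset J\subset I+\mathfrak m^2, \tag{11}$$
which is the first assertion of Theorem 2.

**Step 2: equality of ideals.** We use the following published result.

> **Racinet's theorem** [R, Théorème I]. The scheme $\operatorname{Spec}A/(J+P)$ is a trivial torsor over the affine line under the pro-unipotent $\mathbb Q$-group $\mathsf{DMR}_0$. Consequently, $A/(J+P)$ is a polynomial algebra over $\mathbb Q$.

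Racinet attributes the last consequence to Écalle.

Let $B=A/(I+P)$, let $\mathfrak n$ be its augmentation ideal, and let $\mathfrak a=(J+P)/(I+P)$. By (11), $\mathfrak a\subset\mathfrak n^2$.

Since $B/\mathfrak a$ is a polynomial algebra, the projection $B\to B/\mathfrak a$ has an algebra section. Composing the projection with this section gives an algebra endomorphism $\eta$ of $B$ with $\eta(\mathfrak a)=0$ and $u-\eta(u)\in\mathfrak a$ for all $u\in B$. In particular, $\eta(\mathfrak n)\subset\mathfrak n$.

Write an element $e\in\mathfrak a$ as $e=\sum_iu_iv_i$ with $u_i,v_i\in\mathfrak n$. Then
$$e=e-\eta(e)=\sum_i\big(u_i-\eta(u_i)\big)v_i+\sum_i\eta(u_i)\big(v_i-\eta(v_i)\big)\in\mathfrak a\,\mathfrak n .$$
So $\mathfrak a=\mathfrak a\mathfrak n$. The ideal $\mathfrak a$ is homogeneous, and a nonzero element of least weight in $\mathfrak a$ cannot lie in $\mathfrak a\mathfrak n$. Hence $\mathfrak a=0$.

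This proves Theorem 2. Theorem 1 is the case $N=1$. ∎

**Remark (Hoffman's relations are needed in every weight $n\geq 3$).** Take $N=1$ and $n\ge3$, and consider the linear form $(\,\cdot\,|xy^{n-1})$. It kills every shuffle or stuffle product of two nonempty convergent words, because each word in such a product contains at least two letters $x$. It takes the value $1$ on $\operatorname{ds}(y,xy^{n-2})$. So the finite double shuffle relations, even together with all regularised relations of weights other than $n$, do not generate $J$.

## References

[B] H. Bachmann, *Multiple zeta values*, arXiv:2608.02230.

[BY] H. Bachmann, K. Yaddaden, *On a conjecture of Zhao related to standard relations among cyclotomic multiple zeta values*, arXiv:2411.18952.

[EF] B. Enriquez, H. Furusho, *Double shuffle Lie algebra and special derivations*, arXiv:2505.02265.

[EMSZ] K. Ebrahimi-Fard, D. Manchon, J. Singer, J. Zhao, *Renormalisation group for multiple zeta values*, arXiv preprint, November 2015.

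[H1] M. E. Hoffman, *Multiple harmonic series*, Pacific J. Math. 152 (1992), 275–290.

[H2] M. E. Hoffman, *The algebra of multiple harmonic series*, J. Algebra 194 (1997), 477–495.

[IKZ] K. Ihara, M. Kaneko, D. Zagier, *Derivation and double shuffle relations for multiple zeta values*, Compos. Math. 142 (2006), 307–338.

[KNT] M. Kaneko, M. Noro, K. Tsurumaki, *On a conjecture for the dimension of the space of the multiple zeta values*, in: Software for Algebraic Geometry, IMA Vol. Math. Appl. 148, Springer, 2008, 47–58.

[M] T. Machide, *Computations about formal multiple zeta spaces defined by binary extended double shuffle relations*, Tsukuba J. Math. 47 (2023), 83–111.

[MJPO] Hoang Ngoc Minh, G. Jacob, M. Petitot, N. E. Oussous, *Aspects combinatoires des polylogarithmes et des sommes d'Euler–Zagier*, Sém. Lothar. Combin. 43, Art. B43e.

[R] G. Racinet, *Doubles mélanges des polylogarithmes multiples aux racines de l'unité*, Publ. Math. IHÉS 95 (2002), 185–231; arXiv:math/0202142.

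[Re] M. Ren, *Double shuffle relations and double antipodes*, arXiv:2607.28163.
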